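\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Col}{\textup{\textsc{Col}}}
\newcommand{\Xor}{\textup{\textsc{Xor}}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}

\title{Number-on-Forehead Complexity of Collision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cut each of $N$ numbers from $[N]$ into $k$ blocks, and let the $t$-th of $k$ players see everything except the $t$-th blocks. We show that, for every fixed $k$, deciding whether the list is $1$-to-$1$ or $2$-to-$1$ has quantum communication complexity $N^{1/(3k)}$, up to a logarithmic factor. The same holds for finding a collision among $2N$ or more numbers, and here the lower bound applies to uniformly random inputs and to up to $\Theta(\sqrt{\log N})$ players. For $k\geq3$, even randomised lower bounds were known only when the pigeons barely outnumber the holes. It follows that the weak bit-pigeonhole principle, with any number of pigeons, needs exponential-size tree-like proofs with polynomial inequalities of any fixed degree. Along the way we prove a multiparty lifting theorem for the \Xor{} gadget under noise.
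\end{abstract}

\section{Introduction}

\paragraph{Collision problem}
An input to $\Col_N$ is a list $z\in[N]^N$ promised to be either 1--1 (no number is repeated) or 2--1 (each number that occurs does so exactly twice). The task is to say which. G\"o\"os and Jain~\cite{GJ22} introduced the communication version in which two players each hold one half of every number.

We study this problem for $k\geq2$ players in the \emph{number-on-forehead} model. Let $N=q^k$, where $q$ is a power of two, and write each number as a tuple of blocks $(x^1_i,\dots,x^k_i)\in[q]^k$. The list $x^t=(x^t_1,\dots,x^t_N)$ is on the forehead of player $t$, who sees all the other lists. We call the resulting problem $\Col^k_N$. For $k=2$ it is the problem of~\cite{GJ22}.

\paragraph{Upper bounds}
Player $k$ can group the indices by their first $k-1$ blocks and choose a group $I$ with $|I|\geq q$. If the input is 2--1, then $|I|\leq 2q$ and $I$ splits into colliding pairs. A random subset of $I$ of size $O(\sqrt q)$ then contains a collision with probability $0.9$. Player $k$ can learn $x^k_i$ from player $1$ at a cost of $O(\log N)$ bits, so this gives a randomised protocol of cost $O(N^{1/(2k)}\log N)$, as in~\cite{GJ22}. Running the element distinctness algorithm~\cite{Amb07} on the subset, with each query simulated by communication~\cite{BCW98}, gives a quantum protocol of cost $O(N^{1/(3k)}\log N)$.

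\paragraph{Lower bound}
These protocols involve only two of the players. Our main result says that, for quantum protocols, the others cannot help by more than a logarithmic factor.

\begin{theorem}\label{thm:main}
For every fixed $k\geq2$, the quantum (and hence randomised) communication complexity of $\Col^k_N$ is $\Omega(N^{1/(3k)})$. This holds even with arbitrary shared entanglement.
\end{theorem}

We know of no earlier lower bound for $k\geq3$. For two players, G\"o\"os and Jain proved $\Omega(N^{1/12})$ against quantum protocols, and Yang and Zhang~\cite{YZ24} proved $\tilde\Omega(N^{1/4})$ against randomised ones. We do not determine the randomised complexity for $k\geq3$: its exponent lies between $1/(3k)$ and $1/(2k)$.

\subsection{Application}

\paragraph{Bit-pigeonhole principle}
In the search problem $\PHP^{M,k}_N$ the foreheads hold lists $x^1,\dots,x^k\in[q]^M$, where $M>N=q^k$. The players must find distinct $i,j$ such that $x_i^t=x_j^t$ for every $t$. When $M\geq2N$, some group contains $2q$ of the first $2N$ indices, and these include $q/2$ disjoint colliding pairs. The upper bounds above therefore still apply.

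\paragraph{Lower bounds}
Itsykson and Riazanov~\cite{IR21} proved a number-on-forehead lower bound of $N^{1/(2k)}/2^{O(k)}$ for $M=N+N^{1-1/k}$, by a reduction from set-disjointness. The \emph{weak} regime $M\geq2N$ has been treated for two players~\cite{GJ22,YZ24}, for one-way quantum protocols between two players~\cite{GLYZ26}, and for classical number-in-hand protocols~\cite{BW25}. We handle it in the number-on-forehead model, with a bound that does not depend on $M$.

\begin{theorem}\label{thm:search}
For all integers $k,q\geq2$ and $M>q^k=N$, a quantum protocol of cost $c$ solves $\PHP^{M,k}_N$ on a uniformly random input with probability at most
\[
O\big(16^k(c+k)^3/q\big),
\]
where the implied constant is absolute. In particular, the quantum and randomised communication complexities are at least $N^{1/(3k)}/2^{O(k)}$.
\end{theorem}

The bound is $2^{\Omega(\sqrt{\log N})}$ for all $k\leq\varepsilon\sqrt{\log N}$, where $\varepsilon>0$ is an absolute constant.

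For $N=2^n$, the \emph{bit-pigeonhole formula} has $n$ variables for each pigeon $i\in[M]$, encoding a hole $z_i$. It has a clause ``$z_i\neq a$ or $z_j\neq a$'' for all $i<j$ and all holes $a$. A $\Th(D)$ proof~\cite{BPS07} works with polynomial inequalities of degree at most $D$ and may use any sound inference from two premises. For example, Lov\'asz--Schrijver proofs are $\Th(2)$ proofs.

\begin{corollary}\label{cor:proofs}
Fix $D\geq1$ and let $k=D+1$. For every $M>N$, tree-like $\Th(D)$ refutations of the bit-pigeonhole formula have at least $\exp(N^{1/(6k)-o(1)})$ lines. If $M\leq2^{N^{o(1)}}$, they have at least $\exp(N^{1/(3k)-o(1)})$ lines.
\end{corollary}

For $D\geq2$, the exponential bounds of~\cite{IR21} required $M=(1+o(1))N$.

\subsection{Techniques}

The proof in~\cite{GJ22} composes every bit of $\Col$ with a hard gadget and then \emph{unfolds} each number into all of its preimages. The exponent suffers in proportion to the size of the gadget, and the known hard $k$-party gadgets have size exponential in $k$. Unfolding is lossless for the \Xor{} gadget, in which the foreheads hold additive shares of each number. But \Xor{} has no general lifting theorem: $k$ players can cheaply evaluate any $\F_2$-polynomial of degree $k-1$ in the shared bits.

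We show that \Xor{} does lift once noise is added. Let $G$ be a finite abelian group. A function on $G^M$ has \emph{degree} at most $d$ if it is a sum of functions that each depend on at most $d$ coordinates. Let $\mathrm T_\gamma p(z)=\E[p(y)]$, where independently each $y_i$ equals $z_i$ with probability $\gamma$ and is uniform otherwise.

\begin{theorem}\label{thm:lift}
Let $p(y)$ be the acceptance probability of a $k$-party quantum protocol of cost $c$ on uniformly random $x^1,\dots,x^k\in G^M$ subject to $x^1+\dots+x^k=y$. Let $\gamma=2^{-2k-14}$. For every $\varepsilon\in(0,1)$, the function $\mathrm T_\gamma p$ is pointwise within $\varepsilon$ of a function of degree at most $\lceil2c+\log(5/\varepsilon)\rceil$.
\end{theorem}

For $k=2$ this follows from Parseval's identity; see~\cite{GSTW23} for finer two-party results. For larger $k$ the idea is as follows. Suppose each forehead holds either its share of $z_i$ or a fresh random element, according to one control bit. The sum is $z_i$ if all $k$ control bits are $1$, and otherwise the whole tuple is uniform. So noise on an \Xor{} gadget can be controlled by an \textsc{And} gadget. We then apply Sherstov's discrepancy bound for disjointness~\cite{She16}. The passage from small high-order differences to low degree follows his method of directional derivatives~\cite{She14}. Theorem~\ref{thm:search} combines this argument with an extrapolation due to Zhandry~\cite{Zha12,Zha15}.

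Noise would destroy the exact promise of Theorem~\ref{thm:main}. There we change only a small part of the list at a time and use the rest as a \emph{catalyst}: some of its entries are borrowed to disguise the change, and the same multiset of entries is returned. The total cost of unfolding is then a constant factor in $N$, however many bits each number has.

\section{Tests and gadgets}

\paragraph{Protocols}
Write $x^{-t}$ for the view of player $t$. The players of a quantum protocol start with an arbitrary shared state, which can supply public randomness. In each step, following a fixed schedule, one player applies a unitary that depends on their view and hands one qubit to another player. The \emph{cost} is the number of steps. At the end, player $1$ measures to obtain the output. A randomised blackboard protocol of cost $c$ can be simulated with cost $O(k^2c)$.

A \emph{local reduction} computes the new content of each forehead from the old content of that forehead, possibly using public randomness. It needs no communication.

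\begin{definition}
A $k$-party \emph{test} is a function
\[
F(x)=\langle\psi|\,C_1(x^{-1})\otimes\dots\otimes C_k(x^{-k})\,|\psi\rangle,
\]
where $\psi$ is a unit vector and every $C_t(x^{-t})$ has operator norm at most $1$.
\end{definition}

A $1$-party test is a constant. Tests remain tests when we fix part of the input or apply a deterministic local reduction. For $k\geq2$, they also remain tests when multiplied by any one input bit. The next lemma is the standard decomposition of Yao and Kremer~\cite{Yao93,Kre95}; see~\cite{BBLV13} for its use with many entangled players.

\begin{lemma}\label{lem:tests}
For a protocol of cost $c$, the probability that the output lies in a given set is a sum of $4^c$ tests.
\end{lemma}
\begin{proof}
Handing over a qubit is the operator $\sum_{b\in\{0,1\}}\langle b|_{\rm sender}\otimes|b\rangle_{\rm receiver}$. So the final state is $\sum_{m\in\{0,1\}^c}\bigotimes_tA_{t,m}(x^{-t})|\psi\rangle$, where each $A_{t,m}$ has norm at most $1$. Apply player $1$'s projection and expand the squared norm.
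\end{proof}

\paragraph{A hard gadget}
Fix $L=2^{2k+14}$ and $B=\{0,1\}^L$. We view an element of $B^k$ as an $L\times k$ matrix whose $t$-th column is on forehead $t$. Let $g\colon B^k\to\{0,1\}$ indicate whether the matrix has an all-ones row.

Call a row \emph{selected} if all its entries after the first are $1$, and let $\lambda_k$ be the uniform distribution on unselected rows. To sample from $\mu_b$, where $b\in\{0,1\}$, put the row $(b,1,\dots,1)$ in a uniformly random position and draw the other rows independently from $\lambda_k$. A matrix drawn from $\mu_b$ has exactly $b$ all-ones rows.

We write $\langle\sigma,F\rangle=\sum_x\sigma(x)F(x)$. The following bound is Sherstov's~\cite{She16} in the classical case. We include a proof, by the Cauchy--Schwarz method of~\cite{BNS92}, because we need it for arbitrary entanglement.

\begin{lemma}\label{lem:hard}
For every $d\geq1$ and every test $F$ on $d$ matrices, $|\langle(\mu_1-\mu_0)^{\otimes d},F\rangle|\leq128^{-d}$.
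\end{lemma}
\begin{proof}
Let $\xi_k=\delta_{(1,1,\dots,1)}-\delta_{(0,1,\dots,1)}$ be a signed measure on rows of length $k$, and put
\[
\sigma_{k,\ell}=\sum_{r=1}^{\ell}\lambda_k^{\otimes(r-1)}\otimes\xi_k\otimes\lambda_k^{\otimes(\ell-r)},\qquad n_k=2^{k-1}-1.
\]
We show by induction on $k\geq2$ that, for all $d$, all $\ell_1,\dots,\ell_d\geq0$ and all $k$-party tests $F$,
\begin{equation}\label{eq:ind}
|\langle\sigma,F\rangle|\leq\prod_{j=1}^d2n_k\sqrt{\ell_j},\qquad\text{where }\sigma=\bigotimes_j\sigma_{k,\ell_j}.
\end{equation}
This suffices, since $\mu_1-\mu_0=\sigma_{k,L}/L$ and $2n_k/\sqrt L\leq1/128$.

Write a row as $(w,y)$, where $y$ is its last bit, and let $\pi$ be the law of $w$ under $\lambda_k$. Each of the two selected $w$ has $\pi(w)=1/(2n_k)$ and forces $y=0$. Each of the $2n_{k-1}$ unselected $w$ has $\pi(w)=1/n_k$ and leaves $y$ uniform.

Write the whole input as $(W,Y)$ accordingly, and extend $\pi$ to a product distribution on $W$. Put
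\[
v_W=\sum_Y\sigma(W,Y)\,(C_1\otimes\dots\otimes C_{k-1}\otimes I)|\psi\rangle.
\]
Since $C_k$ does not depend on $Y$, we have $|\langle\sigma,F\rangle|\leq\sum_W\|v_W\|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
|\langle\sigma,F\rangle|^2\leq\sum_W\frac{\|v_W\|^2}{\pi(W)}=\sum_{W,Y,Y'}\frac{\sigma(W,Y)\,\sigma(W,Y')}{\pi(W)}\,F_{Y,Y'}(W).
\end{equation}
Here $F_{Y,Y'}$ is the $(k-1)$-party test with operators $C_t(W,Y')^*C_t(W,Y)$ for $t<k$, where the last register is given to player $1$.

The signed measure on $(W,Y,Y')$ in \eqref{eq:cs} is a product over the $d$ matrices. For a matrix with $\ell$ rows, it is a sum over $r,r'\in[\ell]$ of product measures on the rows $(w,y,y')$. Call $(y,y')$ the \emph{colour} of a row. The factors are as follows.
\begin{itemize}
\item A row other than $r,r'$ carries the probability measure $\lambda_k(w,y)\lambda_k(w,y')/\pi(w)$. Under it, the colours $10$ and $01$ each have probability $\beta=n_{k-1}/(2n_k)$. If $k\geq3$, then given either colour $w$ has law $\lambda_{k-1}$.
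\item If $r\neq r'$, rows $r$ and $r'$ have colours $10$ and $01$, and each carries $\xi_{k-1}$ on $w$.
\item If $r=r'$, this row carries a nonnegative measure of mass $4n_k$.
\end{itemize}
The terms with $r=r'$ thus have total mass $4n_k\ell$.

If $k=2$, then $F_{Y,Y'}$ is constant and $\xi_1$ has total mass zero. Only the terms with $r=r'$ in every matrix survive, and \eqref{eq:ind} follows.

Suppose $k\geq3$. Colour the $\ell$ rows independently as in the first item, and let $\ell'$ and $\ell''$ count the rows coloured $10$ and $01$. The terms with $r\neq r'$ add up to $\beta^{-2}$ times the expectation, over the colouring, of the following product: $\sigma_{k-1,\ell'}$ on the rows coloured $10$, $\sigma_{k-1,\ell''}$ on the rows coloured $01$, and a probability measure on the remaining rows.

Now expand the product over the matrices, choosing for each one either the part $r=r'$ or the part $r\neq r'$. Fix the colours and all rows that do not belong to a copy of $\sigma_{k-1,\cdot}$, and apply the induction hypothesis to the at most $2d$ such copies. Since $\E\sqrt{\ell'\ell''}\leq\E(\ell'+\ell'')/2=\beta\ell$, the right side of \eqref{eq:cs} is at most
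\[
\prod_j\Big(4n_k\ell_j+\frac{4n_{k-1}^2}{\beta}\,\ell_j\Big)=\prod_j4n_k(1+2n_{k-1})\,\ell_j=\prod_j4n_k^2\,\ell_j.\qedhere
\]
\end{proof}

\paragraph{From differences to degree}
For $f\colon\{0,1\}^m\to\mathbb R$, let $P_f(\theta)$ be the expectation of $f$ when its input bits are independently $1$ with probability $\theta$. Then
\begin{equation}\label{eq:mobius}
P_f(\theta)=\sum_{S\subseteq[m]}\theta^{|S|}\sum_{T\subseteq S}(-1)^{|S\setminus T|}f(1_T).
\end{equation}
The $d$-th difference of a function $P$ is
\[
\Delta_h^dP(\theta)=\sum_{b\in\{0,1\}^d}(-1)^{d-|b|}P(\theta+|b|h).
\]
We call $(d,\theta,h)$ \emph{admissible} if $d\geq1$, $\theta,h\geq0$ and $\theta+dh\leq1$.

\begin{lemma}\label{lem:coeff}
Let $P(\theta)=\sum_ja_j\theta^j$ be a real polynomial mapping $[0,1]$ into $[0,1]$, and let $A\geq1$. Suppose $|\Delta_h^dP(\theta)|\leq A\cdot32^{-d}$ for all admissible $(d,\theta,h)$. Then $|a_j|\leq5A\cdot2^{-j}$ for every $j$.
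\end{lemma}
\begin{proof}
We use two classical inequalities. Whitney's inequality, with Sendov's constant~\cite{Sen87}, says that a continuous function on $[0,1]$ whose admissible $d$-th differences are at most $\delta$ in absolute value is uniformly within $6\delta$ of a polynomial of degree less than $d$. Bernstein's inequality says that a polynomial of degree $d$ bounded by $1$ on $[-1,1]$ has modulus at most $(2|w|+1)^d$ at any $w\in\mathbb C$.

For $d\geq1$, choose $P_d$ of degree less than $d$ within $6A\cdot32^{-d}$ of $P$ on $[0,1]$, taking $P_d=P$ once $d>\deg P$. The polynomial $P_{d+1}-P_d$ has degree at most $d$ and is bounded by $7A\cdot32^{-d}$ on $[0,1]$. Substituting $w=2\theta-1$, it is bounded by $7A(11/32)^d$ on the complex disc $|\theta|\leq2$. The constant $P_1$ satisfies $|P_1|\leq1.2A$. Summing over $d$ gives $|P|\leq5A$ on the disc, and Cauchy's estimate finishes the proof.
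\end{proof}

\paragraph{A regular gadget}
We also need a $k$-party counterpart of the regular functions of~\cite{GJ22}, whose inputs can be unfolded locally into entire preimages. We use a masked table lookup in the style of the private simultaneous messages protocols of Feige, Kilian and Naor~\cite{FKN94}.

\begin{lemma}\label{lem:regular}
Let $K=2^\kappa$. There are an $\F_2$-vector space $V=V_1\oplus\dots\oplus V_k$ and a map $\Gamma\colon V\to\F_2^\kappa$ with $\Gamma(0)=0$ and fibres of equal size, such that the following holds. For every $\tau\colon B^k\to\F_2^\kappa$ there are maps $\phi_{t,s}\colon B\to V_t$, for $t\in[k]$ and $s\in[|V|/K]$, such that for every $b\in B^k$,
\[
s\mapsto(\phi_{1,s}(b_1),\dots,\phi_{k,s}(b_k))\quad\text{is a bijection onto }\Gamma^{-1}(\tau(b)).
\]
\end{lemma}
\begin{proof}
An element of $V_t$ consists of a table $U_t\colon B^{t-1}\to\F_2^\kappa$ and, if $t<k$, an index $i_t\in B$. Define $\Gamma=\sum_{t=1}^kU_t(i_1,\dots,i_{t-1})$. The fibres have equal size because $U_1$ is a free additive constant.

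Let $s$ range over all choices of shifts $r=(r_1,\dots,r_{k-1})\in B^{k-1}$ and masks $R_t\colon B^t\to\F_2^\kappa$ for $1\leq t<k$. There are $|V|/K$ choices. With $R_0=0$, define the maps by
\[
i_t=b_t+r_t,\qquad U_t(j)=R_{t-1}(j)+R_t(j,i_t)\quad(t<k),\qquad U_k(j)=R_{k-1}(j)+\tau(j+r,b_k).
\]
The $t$-th component depends only on $b_t$ and $s$. The masks cancel in $\Gamma$, leaving $\tau(b)$. From $b$ and the output we can recover $r$, and then $R_{k-1},\dots,R_1$ in turn. So the map is injective, and by counting it is onto the fibre.
\end{proof}

\section{Lower bound for multiparty collision}

This section proves Theorem~\ref{thm:main}. Constants here may depend on $k$.

Identify $[q]$ with $\F_2^{\log q}$. In the problem $\Col_q\circ\Xor_k$, the foreheads hold $x^1,\dots,x^k\in[q]^q$ and the players must compute $\Col_q(y)$ for $y=x^1+\dots+x^k$. This problem reduces locally to $\Col_N^k$ by the unfolding of~\cite{GJ22}. Replace the $i$-th tuple of shares by the $q^{k-1}$ tuples
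\[
(x_i^1+s_1,\dots,x_i^k+s_k),\qquad s_1+\dots+s_k=0.
\]
These are exactly the tuples with sum $y_i$, each listed once. Hence the new list of $q^k=N$ numbers is 1--1 or 2--1 according as $y$ is. It remains to prove the following.

\begin{theorem}\label{thm:xorcol}
$\Col_q\circ\Xor_k$ has quantum communication complexity $\Omega(q^{1/3})$.
\end{theorem}

We will use the approximate degree of Collision~\cite{AS04,Amb05,Kut05}: if $p\colon[m]^m\to[0,1]$ is at most $1/3$ on all 1--1 lists and at least $2/3$ on all 2--1 lists, then $p$ has degree $\Omega(m^{1/3})$.

Our first step is to let the hard gadget $g$ control a shared value, with the help of a catalyst. Let $G$ be an $\F_2$-vector space. A \emph{local list} in $G$ is a list whose entries have the form $\sum_t\phi_t(b_t)$, as functions of $b\in B^k$. For $o\in G^k$ and $S\subseteq[k]$, write $o_S=\sum_{t\in S}o_t$.

\begin{lemma}\label{lem:catalyst}
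There is a constant $C$, depending only on $k$, with the following property. For all $z\in G$ and $o\in G^k$, there is a local list of length $C$ whose entries, as a multiset, consist of
\begin{enumerate}
\item $2^{k-1}$ copies of $g(b)z$, and
\item a multiset $H$ that does not depend on $b$ and is supported on $\{o_S,\ z+o_S:\emptyset\neq S\subseteq[k]\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $V$ and $\Gamma$ from Lemma~\ref{lem:regular} with $K=2$. For $T\subseteq[k]$, define $\eta_t^T\colon V_t\to G$ by
\[
\eta^T_t(w_t)=\begin{cases}o_t&\text{if }w_t\neq0,\\ z&\text{if }w_t=0\text{ and }t\in T,\\ 0&\text{if }w_t=0\text{ and }t\notin T.\end{cases}
\]
Our list has the entry $\sum_t\eta_t^T(w_t)$ for every $T$ and every $w\in V$ with $\Gamma(w)\equiv g(b)+|T|\pmod2$. It is local by Lemma~\ref{lem:regular}, applied for each $T$ with $\tau=g+|T|$. Its length is $C=2^{k-1}|V|$.

The point $w=0$ occurs for the $2^{k-1}$ sets $T$ with $|T|\equiv g(b)$. Each of them contributes $|T|z=g(b)z$.

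Now let $w\neq0$, and put $S=\{t:w_t\neq0\}$. The entry for $(T,w)$ is $o_S+|T\setminus S|z$. Toggling a fixed element of $S$ in $T$ preserves this entry and changes the parity of $|T|$. So the multiset of entries contributed by $w$ is the same for both values of $g(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xorcol}]
Take a protocol of cost $c$ and error $1/3$ that accepts 2--1 inputs. Let the players first permute the list and re-randomise its shares using public randomness. The acceptance probability then depends only on the multiset of sums. This is so for all inputs, including those outside the promise.

\medskip\noindent\emph{Layers.}
Fix a constant $J$ that is a power of two and satisfies
\begin{equation}\label{eq:J}
J\geq2^{k+5}C\qquad\text{and}\qquad2^{k+2}e^{-(J-3)/8}\leq\frac1{6J}.
\end{equation}
Take $V$ and $\Gamma$ from Lemma~\ref{lem:regular} with $K=2^{k-1}J$. Call the $K$ values of $\Gamma$ \emph{tags}, and divide them into $J$ \emph{layers} of $2^{k-1}$ tags each. For large $q$, write $\F_2^{\log q}=G\oplus V$, where $m=|G|=\Omega(q)$. We call the elements of $G$ \emph{addresses}.

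A \emph{token} $(a,\tau)$ is an address with a tag. It stands for the $|V|/K$ numbers in $\{a\}\times\Gamma^{-1}(\tau)$. A list $z\in G^m$ \emph{placed in layer $j$} stands for the tokens $(z_i,\tau)$, for all $i\in[m]$ and all tags $\tau$ in layer $j$. Placing one list in each layer gives a multiset of $q$ numbers. It is 1--1 if all $J$ lists are 1--1, and it is 2--1 if all $J$ lists are 2--1.

\medskip\noindent\emph{Choosing one layer.}
Start with an independent uniform 1--1 list in each layer, and replace these one at a time by independent uniform 2--1 lists. Some replacement, say in layer $j$, raises the expected acceptance probability by at least $1/(3J)$. Call the other $J-1$ lists the \emph{background}.

An address is \emph{poor} if it occurs in fewer than $J/4$ background lists. It occurs in each of them independently with probability at least $1/2$. By Hoeffding's inequality, it is poor with probability at most $e^{-(J-3)/8}$. By Markov's inequality and \eqref{eq:J}, more than $2^{-k-2}m$ addresses are poor with probability at most $1/(6J)$.

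We can therefore fix a background with at most $2^{-k-2}m$ poor addresses such that
\begin{equation}\label{eq:gap}
\E_{z\text{ 2--1}}[p(z)]-\E_{z\text{ 1--1}}[p(z)]\geq\frac1{6J}.
\end{equation}
Here $p(z)$ is the acceptance probability when $z\in G^m$ is placed in layer $j$.

\begin{claim}\label{cl:degree}
We can write $p=\sum_{\ell\geq0}p_\ell$, where $p_\ell$ has degree at most $\ell$ and $\|p_\ell\|_\infty\leq5\cdot4^c\cdot2^{-\ell}$.
\end{claim}
\begin{proof}
Fix any $z\in G^m$. For $v\in\{0,1\}^m$, let $f(v)=p(v_1z_1,\dots,v_mz_m)$. Define $p_\ell(z)$ to be the coefficient of $\theta^\ell$ in $P_f$. By \eqref{eq:mobius}, $p_\ell$ has degree at most $\ell$ as a function of $z$, and $\sum_\ell p_\ell(z)=P_f(1)=p(z)$. By Lemma~\ref{lem:coeff}, it suffices to show that all admissible $d$-th differences of $P_f$ are at most $4^c\cdot128^{-d}$ in absolute value.

We first reserve a catalyst for each $i=1,\dots,m$ in turn. That is, we choose $o\in G^k$, let $H_i$ be the multiset given by Lemma~\ref{lem:catalyst} for $z_i$ and $o$, and reserve previously unreserved background tokens whose addresses form $H_i$. Tokens are counted with multiplicity.

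To see that this is possible, call an address \emph{unusable} if it has fewer than $C$ unreserved background tokens. An address that is not poor starts with at least $J/4$ tokens, so it becomes unusable only after at least $J/8$ of them are reserved. At most $Cm$ tokens are ever reserved. Hence the number of unusable addresses is always at most
\[
2^{-k-2}m+8Cm/J\leq2^{-k-1}m.
\]
For uniform $o$, each of the $2(2^k-1)$ addresses $o_S$ and $z_i+o_S$ is uniform. By the union bound, some $o$ makes them all usable, and then we can reserve $H_i$.

For $b\in B^k$, let $\mathcal T_i(b)$ consist of the tokens reserved for $i$, together with the $2^{k-1}$ tokens of layer $j$ at address $g(b)z_i$. We show that the numbers represented by $\mathcal T_i(b)$ form a local list in $G\oplus V$.

The local list of Lemma~\ref{lem:catalyst} has the same multiset of addresses as $\mathcal T_i(b)$. For each $b$, fix an address-preserving bijection between the positions of that list and $\mathcal T_i(b)$. This gives each position a tag $\tau(b)$, which is some function of $b$. Apply Lemma~\ref{lem:regular} to this function, and replace the position by $|V|/K$ positions that keep its address and run through $\Gamma^{-1}(\tau(b))$ in the $V$-component. The result is the required local list.

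Now let $(d,\theta,h)$ be admissible. Independently assign each $i\in[m]$ to each of the blocks $1,\dots,d$ with probability $h$, to ``on'' with probability $\theta$, and to ``off'' otherwise. Given $X=(X_1,\dots,X_d)\in(B^k)^d$, let $v_i(X)=g(X_e)$ if $i$ is in block $e$. Let $v_i(X)$ be $1$ if $i$ is on and $0$ if $i$ is off.

For a fixed assignment, we build an input to the protocol from $X$. For every $i$ in block $e$, we use the local list for $\mathcal T_i(X_e)$. All remaining tokens, in the background and in layer $j$, do not depend on $X$, and we share their numbers in any fixed way. This is a local reduction. Its output represents the background together with the list $(v_i(X)z_i)_i$ placed in layer $j$. So $f(v(X))$ is a sum of $4^c$ tests in $X$, by Lemma~\ref{lem:tests}.

If $g(X_e)=b_e$ for all $e$, then over the random assignment the bits $v_i(X)$ are independently $1$ with probability $\theta+|b|h$. Therefore
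\[
\Delta_h^dP_f(\theta)=\E_{\rm assignment}\big\langle(\mu_1-\mu_0)^{\otimes d},\,f(v(\cdot))\big\rangle,
\]
and Lemma~\ref{lem:hard} gives the required bound.
\end{proof}

Truncating the sum in Claim~\ref{cl:degree} gives a function of degree $2c+O(1)$ within $1/(24J)$ of $p$. Average it over all permutations of positions and of addresses. The result has the same degree bound and takes values in $[-1,2]$. It equals a constant $\alpha$ on 1--1 lists and a constant $\alpha'$ on 2--1 lists, with $\alpha'-\alpha\geq1/(12J)$ by \eqref{eq:gap}.

By Jackson's approximation theorem, some univariate polynomial of degree $O(J)$ maps $[-1,2]$ into $[0,1]$, sends $\alpha$ to at most $1/3$ and sends $\alpha'$ to at least $2/3$. Composing with it gives an approximation to $\Col_m$ of degree $O(c+1)$. Hence $c=\Omega(m^{1/3})=\Omega(q^{1/3})$.
\end{proof}

\section{Lower bound for multiparty pigeonhole}

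This section proves Theorems~\ref{thm:lift} and~\ref{thm:search} and Corollary~\ref{cor:proofs}. Constants are absolute unless stated otherwise. Recall that $\gamma=1/L$.

For $z\in G^M$ and $v\in\{0,1\}^M$, let $\mathcal D_{z,v}$ be the following distribution on inputs. The tuples $(x_i^1,\dots,x_i^k)$ are independent for different $i$. The $i$-th tuple is uniform subject to having sum $z_i$ if $v_i=1$, and it is uniform in $G^k$ if $v_i=0$.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Fix $z$, and let $f(v)$ be the acceptance probability under $\mathcal D_{z,v}$. Put $P(\theta)=P_f(\gamma\theta)$, so that $P(1)=\mathrm T_\gamma p(z)$.

Let $(d,\theta,h)$ be admissible, and consider $d$ matrices $X\in(B^k)^d$. Independently assign each $i\in[M]$ to a row: to each of the $dL$ rows of $X$ with probability $\gamma h$, to an extra all-ones row with probability $\gamma\theta$, and to an extra all-zeros row otherwise. This is possible because $dL\gamma h+\gamma\theta\leq1$. Let $v_i(X)$ be the \textsc{And} of the row of $i$.

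Using public randomness, draw for each $i$ a uniform tuple $a_i\in G^k$ with sum $z_i$, and an independent uniform tuple $\tilde a_i\in G^k$. If $u\in\{0,1\}^k$ is the row of $i$, set
\begin{equation}\label{eq:mix}
x_i^t=\begin{cases}a_i^t&\text{if }u_t=1,\\ \tilde a_i^t&\text{if }u_t=0.\end{cases}
\end{equation}
This reduction is local. Any $k-1$ entries of $a_i$ are independent and uniform, so the output has distribution $\mathcal D_{z,v(X)}$. By Lemma~\ref{lem:tests}, for each assignment $f(v(X))$ is an average of sums of $4^c$ tests in $X$.

If $X$ is in the support of $\mu_{b_1}\otimes\dots\otimes\mu_{b_d}$, it has exactly $|b|$ all-ones rows. Over the random assignment, the bits $v_i(X)$ are then independently $1$ with probability $\gamma(\theta+|b|h)$. Therefore
\begin{equation}\label{eq:diff}
\Delta_h^dP(\theta)=\E_{\rm assignment}\big\langle(\mu_1-\mu_0)^{\otimes d},\,f(v(\cdot))\big\rangle.
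\end{equation}
By Lemmas~\ref{lem:hard} and~\ref{lem:coeff}, the $j$-th coefficient of $P$ is at most $5\cdot4^c\cdot2^{-j}$ in absolute value. Since $f(1_T)$ depends only on $z_T$, equation \eqref{eq:mobius} shows that this coefficient has degree at most $j$ as a function of $z$. Dropping the coefficients with $j>2c+\log(5/\varepsilon)$ changes $P(1)$ by at most $\varepsilon$ once we round this threshold up.
\end{proof}

To apply this argument to a search problem, we use the following form of Zhandry's small-range argument~\cite{Zha12,Zha15}.

\begin{lemma}\label{lem:range}
Let $|G|=q$, $d\geq1$ and $\Phi(z)=\sum_{|S|\leq d}\Phi_S(z_S)$. Suppose that each $\Phi_S$ vanishes whenever the entries of $z_S$ are distinct. Then, for uniform $z\in G^M$,
\[
|\E\,\Phi(z)|\leq4d^3\|\Phi\|_\infty/q.
\]
\end{lemma}
\begin{proof}
We may assume that $\|\Phi\|_\infty=1$ and $d^3\leq q$. For $r\in[q]$, choose a random $r$-element subset of $G$ and draw each $z_i$ independently and uniformly from it. A given $s$-tuple with $b$ distinct entries appears as $z_S$ with probability
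\[
r^{-s}\prod_{l<b}\frac{r-l}{q-l}=(1/r)^{s-b}\prod_{l<b}\frac{1-l/r}{q-l}.
\]
Only tuples with $b<s$ contribute to $\Phi$. So the expectation of $\Phi$ is $R(1/r)/r$ for a polynomial $R$ of degree less than $d$, and $|R(1/r)|\leq r$ for all $r\in[q]$. The uniform distribution is the case $r=q$. It remains to show that $|R(1/q)|\leq4d^3$.

Let $r_d=1$ and $r_i=\lceil r_{i+1}(i+1)^2/i^2\rceil$ for $1\leq i<d$. Then $i^2r_i\leq\sum_{l=i}^dl^2\leq d^3$, so every $r_i$ lies in $[q]$. Also $r_i/r_j\geq j^2/i^2$ for $i<j$, and hence $|1-r_i/r_j|\geq|1-j^2/i^2|$ for all $i\neq j$. Lagrange interpolation at the points $1/r_1,\dots,1/r_d$ gives
\[
|R(1/q)|\leq\sum_{j=1}^dr_j\prod_{i\neq j}\frac{1/r_i}{|1/r_i-1/r_j|}\leq\sum_{j=1}^d\frac{d^3}{j^2}\prod_{i\neq j}\frac{i^2}{|i^2-j^2|}.
\]
The last product equals $2(d!)^2/((d-j)!\,(d+j)!)$, which is at most $2$. The sum is therefore at most $\pi^2d^3/3<4d^3$.
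\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Identify $[q]$ with $G=\mathbb Z_q$, and let $\delta$ be the success probability on uniform inputs. Let $f_z(v)$ be the probability that, on an input from $\mathcal D_{z,v}$, the protocol outputs a pair $i\neq j$ with
\[
v_i=v_j=1\qquad\text{and}\qquad z_i=z_j.
\]
Put $\Phi(z)=P_{f_z}(\gamma)$. We estimate $\E\,\Phi(z)$ for uniform $z$ in two ways.

\medskip\noindent\emph{From below.}
When $z$ is uniform, the input is uniform and independent of $v$. So with probability $\gamma^2\delta$ the protocol finds a collision $i,j$ that also has $v_i=v_j=1$. Colliding tuples have equal sums, so in that case $z_i=z_j$. Thus $\E\,\Phi\geq\gamma^2\delta$.

\medskip\noindent\emph{From above.}
Fix $z$ and apply the reduction \eqref{eq:mix}. For a fixed assignment of indices to rows,
\[
f_z(v(X))=\sum_{\rho,\rho'}\textsc{And}(\rho)\,\textsc{And}(\rho')\,\Pr[\text{the output lies in }O_{\rho,\rho'}].
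\]
Here $\rho$ and $\rho'$ range over the $dL$ rows of $X$ and the extra all-ones row. The set $O_{\rho,\rho'}$ consists of the pairs $i\neq j$ with $z_i=z_j$ that are assigned to $\rho$ and $\rho'$; it does not depend on $X$.

A test multiplied by input bits is a test. So $f_z(v(X))$ is an average of sums of at most $(dL+1)^24^c\leq4^dL^24^c$ tests. Identity \eqref{eq:diff} holds with $f_z$ in place of $f$. By Lemma~\ref{lem:hard}, the polynomial $\theta\mapsto P_{f_z}(\gamma\theta)$ satisfies the hypothesis of Lemma~\ref{lem:coeff} with $A=L^24^c$. Writing $\Phi_j(z)$ for its $j$-th coefficient, we get
\[
\Phi=\sum_j\Phi_j,\qquad\|\Phi_j\|_\infty\leq5A\cdot2^{-j}.
\]

The value $f_z(1_T)$ depends only on $z_T$, and it is zero if the entries of $z_T$ are distinct. By \eqref{eq:mobius}, each $\Phi_j$ therefore has the form required by Lemma~\ref{lem:range}, with sets of size $j$.

Let $e=\lceil\log(5A)\rceil=O(c+k)$. Then $\|\Phi_j\|_\infty\leq2^{e-j}$. Since $0\leq\Phi\leq1$, it follows that $\|\sum_{j\leq e}\Phi_j\|_\infty\leq2$. Apply Lemma~\ref{lem:range} to this partial sum and to each later term:
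\[
\gamma^2\delta\leq\E\,\Phi\leq\frac4q\Big(2e^3+\sum_{j>e}j^32^{e-j}\Big)=O(e^3/q).
\]
As $\gamma^{-2}=O(16^k)$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proofs}]
We follow the usual simulation of tree-like proofs by protocols~\cite{BPS07}. Constants may now depend on $k$.

Consider a refutation with $s$ lines. The clauses it uses mention $M'$ pigeons, where $N<M'\leq\min\{M,2s\}$. Set all other variables to $0$. Give each forehead $\lfloor n/k\rfloor$ bits of every remaining pigeon, and set the leftover bits to $0$. Thus $q=2^{\lfloor n/k\rfloor}=\Omega(N^{1/k})$.

Viola~\cite{Vio15} showed that $k$ players can evaluate a polynomial threshold function of degree $k-1$ in $\nu$ variables using $O(\log\nu)$ bits of public-coin communication, with error $1/3$. Repeating this $O(\log\log s)$ times makes the error $o(1/\log s)$.

The players search for a falsified clause by repeatedly evaluating a line that splits the remaining proof tree in a balanced way. They keep the subtree of that line if it is false, and they discard the subtree if it is true. After $O(\log s)$ evaluations they reach a falsified clause, which names a collision. Theorem~\ref{thm:search} now gives
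\[
\log s\cdot\log\log s\cdot\log(M'n)=\Omega(N^{1/(3k)}).
\]
We always have $\log(M'n)=O(\log s)$, which yields the first bound. If $M\leq2^{N^{o(1)}}$, then $\log(M'n)=N^{o(1)}$, which yields the second.
\end{proof}

\end{document}
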